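\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\QQ}{{\mathfrak Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\ab}{{\operatorname{ab}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}
\title[Hilbert's Tenth Problem for Division Towers]{Hilbert's Tenth
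Problem for the Division Towers of Elliptic Curves with Complex
Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ with complex multiplication by
an imaginary quadratic field $K$, and let $p$ be any prime. We prove
that Hilbert's Tenth Problem is undecidable over the field
$\Q(E[p^\infty])$. The same holds for the $\Z_p^2$-extension of $K$,
and for the maximal abelian extension of $K$ unramified outside any
nonempty finite set of primes. These are statements about the fields
themselves, which have infinite degree over $\Q$, and not only about
their rings of integers. The proof uses division algebras to impose a
condition at all primes above an unknown prime, and the Galois action
on torsion points to arrange these primes into a grid on which a
computation takes place. It needs neither the $abc$ conjecture nor the
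undecidability of Hilbert's Tenth Problem over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

The tenth of Hilbert's problems asked for a procedure that recognizes
which polynomials with integer coefficients have a zero in the
integers. By the work of Davis, Putnam and Robinson \cite{DPR} and of
Matijasevi\v{c} \cite{Mat}, there is no such procedure.

The corresponding questions for finite extensions of $\Q$ have been
answered recently. Rings of integers were treated by Koymans and Pagano
\cite{KP} and by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}.
Undecidability over $\Q$ was announced by OpenAI \cite{OAI}. Bhargava
and Burungale \cite{BB1,BB2} have given diophantine definitions of $\Z$
in $\Q$ and in every number field; see also Pasten and Vidaux
\cite{PV}. These arguments rest on a height inequality over the given
field, which in general is deduced from OpenAI's proof of the $abc$
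conjecture. They say nothing about an infinite union of number fields.

In infinite degree both answers occur. The field of all algebraic
numbers and the field of all totally real numbers \cite{FHV} are
decidable. On the other hand, adjoining to $\Q$ the square roots of a
nonrecursive set of primes makes even equations in one unknown
undecidable. The real question concerns the fields that arise in
arithmetic, such as $\Z_p^d$-extensions and division towers of elliptic
curves. For many such fields the full first-order theory is
undecidable, by results of Videla \cite{Vid}, Shlapentokh \cite{Shl},
and Mazur, Rubin and Shlapentokh \cite{MRS1}. For some of them Hilbert's
Tenth Problem over the ring of integers is undecidable; see \cite{MRS2}
and \cite[Section~5]{MRS3}. To our knowledge Hilbert's Tenth Problem
over the field itself has not been settled for any $\Z_p^d$-extension or
division tower. We fix our conventions and then state the result.

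\begin{defn}
Let $F$ be an algebraic extension of $\Q$.\\
1. {\em Hilbert's Tenth Problem over $F$} is the problem of deciding
whether a given polynomial with coefficients in $\Z$, in any number of
variables, has a zero with coordinates in $F$.\\
2. A subset of $F^n$ is {\em diophantine} if it is a projection of the
set of solutions in $F^{n+m}$ of a finite system of polynomial
equations with coefficients in $F$.
\end{defn}

For a prime $\pp$ of a number field $K$ we write $K(\pp^\infty)$ for
the union of the ray class fields of $K$ modulo the powers of $\pp$.

\begin{thm}\label{main}
Let $K$ be an imaginary quadratic field of class number one. Let $F$ be
an abelian extension of $K$ that is unramified outside a finite set of
primes. Suppose that $F\cdot K(\pp^\infty)$ has finite degree over $F$
for some prime $\pp$ of $K$. Then Hilbert's Tenth Problem over $F$ is
undecidable.
\end{thm}

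\begin{cor}\label{examples}
Let $p$ be any prime, and let $K$ be as above. Hilbert's Tenth Problem
is undecidable over each of the following fields:
\begin{enumerate}
\item $\Q(E[p^\infty])$, for any elliptic curve $E/\Q$ with complex
multiplication;
\item the $\Z_p^2$-extension of $K$;
\item the $\Z_p$-extension of $K$ unramified outside $\pp$, when
$p=\pp\bar\pp$ splits in $K$;
\item the maximal abelian extension of $K$ unramified outside a given
nonempty finite set of primes.
\end{enumerate}
\end{cor}

We do not obtain a diophantine definition of $\Z$ in these fields. The
method needs an elliptic curve with infinitely many torsion points over
a finite extension of $F$, so it does not apply to the cyclotomic
$\Z_p$-extension.

The idea of the proof is as follows. A division algebra whose degree is
prime to that of the tower stays ramified throughout the tower. So a
single diophantine condition can speak about {\em all} primes of $F$
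above an unknown prime $\qq$ of a fixed number field. Suppose that a
point $R\in E(F)$ reduces to zero at one of these primes. Theorems of
Rohrlich and Rubin imply that its reductions at certain conjugate
primes run through the generators of a cyclic $p$-group. Power residue
symbols color these generators, and multiplication by two fixed
integers gives two commuting shifts. In this way we can ask for a
coloring of $\Z^2$ that obeys given local rules, and such rules can
simulate a counter machine.

Several of the tools are due to others. Eisentr\"ager \cite{Eis}
defined integrality by reduced traces in a division algebra, and used
the fact that the algebra survives in an infinite extension of degree
prime to its index. We use the form of this definition due to Poonen
\cite{Poo09} and Dittmann \cite{Dit}. Koenigsmann \cite{Koe} used the
reciprocity law to make an existential formula produce a ramified
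prime. The approximation of rational numbers by quotients of
coordinates on an elliptic curve goes back to Denef \cite{Den} and
Poonen \cite{Poo02}, and is also used in \cite{PV}. The coding of
finite sets by power residues is Duret's \cite{Dur}, and the passage
from machines to local rules is in the spirit of the domino problem
\cite{Ber}.

\section{Background}

Here we collect the results on division algebras, elliptic curves and
machines that will be quoted later. A {\em prime} of an algebraic
extension of $\Q$ always means a nonarchimedean prime, and $\kappa(w)$
denotes the residue field of the prime $w$.

\begin{defn}[Cyclic algebras]
Let $\ell$ be a prime number, and let $M$ be a field containing a fixed
primitive $\ell$-th root of unity $\zeta$. For $a,b\in M^*$ we denote
by $(a,b)$ the central simple $M$-algebra of degree $\ell$ with
generators $I,J$ and relations
\[
I^\ell=a,\qquad J^\ell=b,\qquad JI=\zeta IJ.
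\]
\end{defn}

We write $\tr$ and $\nr$ for the reduced trace and norm. A central
simple algebra $A$ over a number field has an invariant
$\inv_wA\in\Q/\Z$ at every prime $w$, and it is {\em ramified} at $w$
if $\inv_wA\neq0$.

\begin{thm}\label{cft}
Let $M$ be a totally imaginary number field.
\begin{enumerate}
\item The invariants of a central simple $M$-algebra have sum zero.
Every finitely supported family in $\frac1\ell\Z/\Z$ with sum zero is
the family of invariants of an algebra of degree $\ell$.
\item Under a finite extension of $M$, each invariant is multiplied by
the local degree.
\item Let $\zeta\in M$, and let $w\nmid\ell$ be a prime at which $a$ is
a unit. Then $\inv_w(a,b)=\chi(w)\ord_wb$. Here $\chi(w)$ is the image
of the Frobenius element of $w$ under an embedding of
$\Gal(M(a^{1/\ell})/M)$ into $\frac1\ell\Z/\Z$ that is independent of
$w$ and $b$. In particular, $\chi(w)=0$ exactly when $a$ is an
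$\ell$-th power in $\kappa(w)$.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Sections~30--32]{Rei}.
\end{proof}

\begin{thm}\label{traces}
Let $A$ be a central simple algebra of prime degree over a totally
imaginary number field $M$. An element of $M$ is integral at all primes
where $A$ is ramified if and only if it equals $\tr\alpha-\tr\beta$ for
some $\alpha,\beta\in A$ with $\nr\alpha=\nr\beta=1$.
\end{thm}
\begin{proof}
See \cite[Proposition~2.9]{Dit}.
\end{proof}

{\bf Notation.} From now on $K$ is an imaginary quadratic field of
class number one with ring of integers $\OO_K$. We fix an elliptic
curve $E\colon y^2=f(x)$, with $f\in\Z[x]$ a monic cubic, whose
endomorphism ring is $\OO_K$. Its Hecke character over $K$ is
$\varphi$. For an idele $s$ of $K$, let $[s,K]\in\Gal(K^{\ab}/K)$ be
its Artin symbol.

\begin{thm}\label{cm}
The torsion points of $E$ are defined over $K^{\ab}$. For every prime
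$\pp$ of $K$, the field $K(E[\pp^\infty])$ is a finite extension of
$K(\pp^\infty)$ and is ramified over $K$ at only finitely many primes.
If $u\in\Z_p^*\subset(\OO_K\otimes\Z_p)^*$ is close enough to $1$, then
$[u^{-1},K]$ acts on $E[p^\infty]$ as multiplication by $u$, and it
fixes the torsion points of order prime to $p$.
\end{thm}
\begin{proof}
See \cite[Chapter~II, Theorems~2.3, 5.6 and 9.1]{Sil}. Ramification
occurs only at $\pp$ and at the primes of bad reduction.
\end{proof}

A character $\rho$ of $\Gal(K^{\ab}/K)$ is {\em anticyclotomic} if
$\rho(\tau\sigma\tau^{-1})=\rho(\sigma)^{-1}$ for all $\sigma$, where
$\tau$ is complex conjugation.

\begin{thm}[Rubin, Rohrlich]\label{RR}\
\begin{enumerate}
\item Let $M/K$ be a finite abelian extension. If a character $\rho$ of
$\Gal(M/K)$ occurs in $E(M)\otimes\C$, then
$L(\varphi\rho,1)\,L(\varphi\rho^{-1},1)=0$.
\item Fix a finite set of primes. Among the characters $\rho$ of finite
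order that are unramified outside this set and satisfy
$L(\varphi\rho,1)=0$, all but finitely many are anticyclotomic.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is Rubin's extension of the Coates--Wiles theorem
\cite{Rub81}; see also \cite[Section~11]{Rub91}. Part (2) is contained
in the main result of \cite{Roh}.
\end{proof}

\begin{lem}\label{weil}
Let $X$ be a subset of $\F_q$, where $q\equiv1\pmod\ell$ is
sufficiently large in terms of $\ell$ and $\#X$. For every
$Y\subseteq X$ there is $c\in\F_q$ such that
\[
Y=\{x\in X: x-c \text{ is not an $\ell$-th power}\}.
\]
\end{lem}
\begin{proof}
By Weil's bound \cite[Theorem~5.41]{LN}, the number of $c$ for which
the elements $x-c$ lie in prescribed classes of $\F_q^*/\F_q^{*\ell}$
is $q\ell^{-\#X}+O(\#X\sqrt q)$.
\end{proof}

\begin{defn}[Counter machines]
A {\em machine} has two counters, numbered $1$ and $2$, and finitely
many states. Three of the states are called {\sf start}, {\sf accept}
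and {\sf reject}. Every state other than the last two carries one
instruction, of one of the following kinds:
\begin{itemize}
\item add $1$ to counter $\nu$ and go to state $s'$;
\item if counter $\nu$ is zero, go to $s'$, and otherwise subtract $1$
from it and go to $s''$.
\end{itemize}
The machine begins in {\sf start} with both counters zero. It {\em
accepts} or {\em rejects} if it reaches the state of that name.
\end{defn}

\begin{thm}\label{minsky}
No recursive set of machines contains all accepting machines and no
rejecting machine.
\end{thm}
\begin{proof}
There are disjoint recursively enumerable sets that no recursive set
separates, and two counters suffice to simulate a Turing machine
\cite[Chapter~14]{Min}.
\end{proof}

The last lemma allows us to use algebraic coefficients and to enlarge
the field.

\begin{lem}\label{coeff}
Let $F$ be an abelian extension of $K$, let $F'/F$ be finite, and let
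$L\subset F'$ be a number field. If Hilbert's Tenth Problem over $F$ is
decidable, then so is the solvability in $F'$ of finite systems of
polynomial equations with coefficients in $L$.
\end{lem}
\begin{proof}
A basis of $F'/F$ turns such a system into one over $F$ with
coefficients in a fixed number field $L_1\subset F$. There are finitely
many embeddings $L_1\to F$. By compactness, one that does not extend to
an endomorphism of $F$ already fails to extend to some number field in
$F$. So there is a number field $\Q(\alpha)$ between $L_1$ and $F$ such
that every embedding $\Q(\alpha)\to F$ agrees on $L_1$ with an
endomorphism of $F$. Every endomorphism of $F$ is an automorphism.
Hence solvability is unchanged if we replace $\alpha$ by a new unknown
that satisfies the minimal polynomial of $\alpha$. We now have a system
over $\Z$. It can be combined into one equation, because some binary
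form over $\Z$ has no nontrivial zero in $F$.
\end{proof}

\section{An automorphism and a diophantine set of constants}

We call an abelian extension of $K$ a {\em tower} if it is unramified
outside a finite set of primes.

\begin{lem}\label{twist}
Let $F$ be a tower. There is an integer $d\neq0$ such that the curve
$E_d\colon dy^2=f(x)$ has a point of infinite order over $\Q$, and such
that the torsion subgroup of $E_d(F)$ is killed by $2$.
\end{lem}
\begin{proof}
Choose two odd primes $r_1\neq r_2$ that are unramified in $F/\Q$, that
do not divide the discriminant of $f$, and modulo which $f$ has a root.
Choose $x_0\in\Z$ such that each $r_i$ divides $d=f(x_0)$ exactly once.
An inertia group at $r_i$ fixes $F$ and the torsion of $E$ of order
prime to $r_i$, but it moves $\sqrt d$. So one of its elements acts as
$-1$ on the torsion of $E_d$ of order prime to $r_i$. Using both
primes, we see that $2$ kills the torsion of $E_d(F)$. The point
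$(x_0,1)$ is not killed by $2$, so it has infinite order.
\end{proof}

{\bf Notation.} Let $F$ and $\pp$ be as in Theorem~\ref{main}. Let
$\pi$ generate $\pp$, and let $p$ be the rational prime below $\pp$.
Fix a prime $\ell\neq p$ that is unramified in $F/\Q$. The group
$\Gal(F/K)$ is a quotient of the product of the local unit groups at
the ramified primes, so it has an open subgroup of order prime to
$\ell$. This stays true if we replace $F$ by a tower of finite degree
over $F$, which Lemma~\ref{coeff} permits. By Theorem~\ref{cm} and
Lemma~\ref{twist} we may therefore assume that
$E[\pp^\infty]\subset E(F)$, and that there is a number field $k$ with
$K\subseteq k\subset F$ such that
\begin{itemize}
\item every finite extension of $k$ in $F$ has degree prime to $\ell$,
\item $k$ contains a primitive $\ell$-th root of unity $\zeta$, and
\item $E(k)$ contains $E[\pi]$ and a point $P$ of infinite order.
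\end{itemize}

\begin{prop}\label{gamma}
There are an element $\gamma\in\Gal(F/k)$, an integer $u>1$ with
$u\equiv1\pmod{p^2}$, and a set $\CC\subset F$ that is diophantine with
coefficients in $k$, with the following properties.
\begin{enumerate}
\item $\gamma U=uU$ for every $U\in E(F)$ of $p$-power order.
\item $\gamma R-R$ has $p$-power order for every $R\in E(F)$.
\item $\gamma$ fixes every element of $\CC$.
\item $\CC\cap k$ is dense in $\prod_{v\in D}k_v$ for every finite set
$D$ of primes of $k$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $d$ as in Lemma~\ref{twist} for the present field $F$, and let
$F'=F(\sqrt d)$. This is a tower. By Theorem~\ref{RR}, all but finitely
many of the characters of $\Gal(F'/K)$ that occur in $E(F')\otimes\C$
are anticyclotomic.

Let $u=(1+p^m)^2$, viewed in $\Z_p^*$, and let $\gamma=[u^{-1},K]$.
Then $\gamma$ is the square of an element that commutes with complex
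conjugation, so every anticyclotomic character is trivial on it. As $m$
grows, $\gamma$ tends to $1$. We take $m\geq2$ so large that
Theorem~\ref{cm} applies, that $\gamma$ fixes $k(\sqrt d)$, and that
the finitely many other characters are trivial on $\gamma$. Then (1)
holds, and $\gamma R-R$ is a torsion point for every $R\in E(F')$.

Let $U=\gamma R-R$, and let $U'$ be its component of order prime to
$p$. Since $\gamma^{p^n}$ tends to $1$, we have
$\sum_{0\le i<p^n}\gamma^iU=\gamma^{p^n}R-R=0$ for some $n$. As
$\gamma$ fixes $U'$, this gives $p^nU'=0$. So $U'=0$, which proves (2).

The curve $E_d$ is isomorphic to $E$ over $k(\sqrt d)$. Hence for
$Q\in E_d(F)$ the point $\gamma Q-Q$ is a torsion point of $E_d(F)$,
and is killed by $2$. So $\gamma$ fixes $2E_d(F)$ pointwise. Let
$z=x/y$, which is a local parameter at the origin of $E_d$. Let $\CC_0$
be the set of all quotients $z(Q)/z(Q')$ that are defined, where $Q$
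and $Q'$ are nonzero points of $2E_d(F)$. This set is diophantine and
is fixed pointwise by $\gamma$.

Let $Q_0\in2E_d(\Q)$ have infinite order. The points $Q_j=j!\,Q_0$ tend
to zero in $E_d(\Q_r)$ for every prime $r$. So for nonzero integers $n$
and $n'$, the rational numbers $z(nQ_j)/z(n'Q_j)$ tend to $n/n'$ in
every $\Q_r$. Thus $\CC_0\cap\Q$ is dense in every finite product of
the fields $\Q_r$. If $\omega_1,\dots,\omega_g$ is a basis of $k/\Q$,
then $\CC=\omega_1\CC_0+\dots+\omega_g\CC_0$ satisfies (3) and (4).
\end{proof}

Note that $E(F)$ may have infinite rank. Property (2) takes the place
of finite generation.

\begin{lem}\label{indivisible}
There is an integer $t\geq1$ such that $P\notin\pi^tE(F)$.
\end{lem}
\begin{proof}
Suppose that $P=\pi^tP'$ with $P'\in E(F)$. Then $\sigma P'-P'$ lies in
$E[\pp^\infty]$ for all $\sigma\in\Gal(F/k)$. Choose
$T\in E[\pp^\infty]$ with $(u-1)T=\gamma P'-P'$, so that $\gamma$ fixes
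$P''=P'-T$. Since $\Gal(F/k)$ is abelian, $\gamma$ also fixes each of
the points $\sigma P''-P''\in E[\pp^\infty]$. These points are
therefore killed by $u-1$, and so $(u-1)P''\in E(k)$. Thus $(u-1)P$ is
divisible by $\pi^t$ in $E(k)$ modulo torsion. By the Mordell--Weil
theorem this fails for large $t$.
\end{proof}

Fix $T_0\in E[\pp^\infty]$ such that $(u-1)T_0$ has order exactly $p$.
Let $\theta$ be the product of $x(T_0)$ with a positive integer, chosen
so that $\theta$ is an algebraic integer. We have
$\gamma^\nu T_0=T_0+\nu(u-1)T_0$, and $T_0$ has order at least $p^3$.
So $\gamma^\nu T_0\neq\pm T_0$ when $p\nmid\nu$, and therefore
\begin{equation}\label{theta}
\gamma^\nu\theta\neq\theta\quad\text{whenever }p\nmid\nu.
\end{equation}

\section{Integrality at an unknown prime}

Let $A$ be a central simple algebra of degree $\ell$ over a number
field between $k$ and $F$. The local degrees in $F/k$ are prime to
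$\ell$. By Theorem~\ref{cft}(2), whether $A$ is ramified below a given
prime of $F$ is therefore not affected by enlarging the number field
inside $F$. We let $\Delta(A)$ be the set of primes of $F$ below which
$A$ is ramified, and we put
\[
\OO(A)=\{x\in F:\ord_wx\geq0\text{ for all }w\in\Delta(A)\}.
\]
Theorem~\ref{traces}, applied to the number fields inside $F$, gives
\begin{equation}\label{integral}
\OO(A)=\{\tr\alpha-\tr\beta:\alpha,\beta\in A\otimes F,\
\nr\alpha=\nr\beta=1\}.
\end{equation}

{\bf Notation.} Fix a prime $v_0\nmid\ell$ of $k$ and an algebraic
integer $a\in k$ with $\ord_{v_0}a=1$. For $b\in F^*$ we write
$\Delta(b)$ and $\OO(b)$ for the sets attached to the algebra $(a,b)$.
By \eqref{integral}, the relation $x\in\OO(b)$ is diophantine in the
pair $(x,b)$, and $\sigma\OO(b)=\OO(\sigma b)$ for all
$\sigma\in\Gal(F/k)$.

Fix a finite set $S$ of primes of $k$ whose cardinality is divisible by
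$\ell$. We require $S$ to contain the primes dividing $2\ell pa$ or the
discriminant of $f$, and the primes below those that divide a nonzero
difference $\sigma\theta-\theta$ with $\sigma\in\Gal(F/k)$. Let $A_0$
be the algebra of degree $\ell$ over $k$ with invariant $1/\ell$ at the
primes in $S$ and $0$ elsewhere. Let $N$ be $\ell^2$ times the product
of the rational primes below $S$. By Hensel's lemma, an element that is
congruent to $1$ modulo $N$ at a prime above $S$ is an $\ell$-th power
in the completion.

Choose $b_0\in k$ that is a unit at all primes in $S$, is not an
$\ell$-th power modulo $v_0$, and is an $\ell$-th power in $k_v$ for
the other $v\in S$. Then $\iota=\inv_{v_0}(a,b_0)$ is nonzero, because
$(a,b_0)$ is opposite to $(b_0,a)$. The set
\[
\BB=b_0+N\,\OO(A_0)
\]
is diophantine, and its elements are units at all primes above $S$. For
a prime $\qq\notin S$ of $k$, let $\chi(\qq)$ be as in
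Theorem~\ref{cft}(3).

\begin{lem}\label{oneprime}\
\begin{enumerate}
\item Let $b\in\BB$. The primes of $\Delta(b)$ above $S$ are exactly
those above $v_0$, and $\Delta(b)$ contains a prime that is not above
$S$.
\item Let $M$ be a number field between $k$ and $F$. Let $\qq\notin S$
be a prime of $k$ that splits completely in $M$ and satisfies
$\chi(\qq)=-[M:k]\,\iota$. Let $\QQ$ be a prime of $M$ above $\qq$.
Then there is $b'\in\BB\cap M$ with $\ord_\QQ b'=1$ such that
$\Delta(b')$ consists of the primes above $v_0$ and above $\QQ$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $b\in\BB\cap M$, with $M$ a number field between $k$ and $F$. Then
$b/b_0$ is a local $\ell$-th power at every prime of $M$ above $S$. So
$(a,b)$ and $(a,b_0)$ have the same invariants at these primes, and the
sum of these invariants is $[M:k]\,\iota\neq0$. Now (1) follows from
Theorem~\ref{cft}(1).

For (2), choose $\beta\in\BB\cap M$ with $\ord_\QQ\beta=1$. The ideal
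$\beta\QQ^{-1}$ is prime to $S$. Its ray class modulo the $S$-part of
$N$ contains a prime $\QQ'\neq\QQ$ that is not above $S$. This gives
$b'\in\BB\cap M$ with $(b')=\QQ\QQ'$. The invariant of $(a,b')$ at
$\QQ$ is $\chi(\qq)$, which cancels the sum of the invariants above
$S$. The only other prime that could be ramified is $\QQ'$, and by
reciprocity it is not.
\end{proof}

\section{Colorings and counter machines}

Let $\MM$ be a machine. Its {\em colors} are its states, the elements
of $\Z/\ell\Z$, and one more color called {\sf box}. A {\em coloring}
of a set assigns to each of its elements a set of colors.

Let $\eps_1,\eps_2$ be the standard basis of $\Z^2$. Given a coloring
of $\Z^2$, we say that a cell $z\in\Z^2$ is {\em inside} if it has the
color {\sf box}. We call $z$ a {\em corner} if $z$ is inside but
$z-\eps_1$ and $z-\eps_2$ are not.

\begin{defn}
A coloring of $\Z^2$ is {\em admissible} if the following rules hold at
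every cell $z$.
\begin{enumerate}
\item[(R1)] Let $\{\nu,\mu\}=\{1,2\}$. If $z$ and $z-\eps_\nu$ are
inside, then $z-\eps_\mu$ is inside if and only if $z-\eps_1-\eps_2$ is
inside.
\item[(R2)] If $z$ is colored by some state, then $z$ is inside. If $z$
is a corner, then it has the color {\sf start}. It does not have the
color {\sf reject}.
\item[(R3)] Suppose that $z$ is colored by a state that carries an
instruction. If the instruction is of the first kind, then $z+\eps_\nu$
has the color $s'$. If it is of the second kind, then $z$ has the color
$s'$ when $z-\eps_\nu$ is not inside, and $z-\eps_\nu$ has the color
$s''$ when it is inside.
\item[(R4)] The cell $z$ has exactly one color $n(z)$ in $\Z/\ell\Z$.
Unless $z$ is a corner, $z-\eps_1$ has the color $n(z)-1$.
\end{enumerate}
The rules at $z$ involve only the $3\times3$ square centered at $z$. We
call a colored $3\times3$ array {\em admissible} if they hold at its
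center.
\end{defn}

\begin{lem}\label{reject}
If $\MM$ rejects, then no admissible coloring of $\Z^2$ is invariant
under a translation $p^r\eps_1$ with $r\geq0$.
\end{lem}
\begin{proof}
Suppose that there is such a coloring. Since $\ell\nmid p^r$, rule (R4)
shows that there is a corner. We may assume that it is $(0,0)$.

\noindent{\bf Claim:} If $\MM$ reaches the state $s$ with counters
$(i,j)$, then the cell $(i,j)$ has the color $s$. Moreover, a cell of
$[-1,i]\times[-1,j]$ other than $(-1,-1)$ is inside exactly when both
of its coordinates are nonnegative.

\noindent{\bf Proof of Claim:} We use induction on the number of steps.
At the start the claim holds by (R2). Suppose that it holds at some
step. Then $(i,j)-\eps_\nu$ is inside exactly when counter $\nu$ is
positive. So by (R3) the cell given by the next counter values is
colored by the next state, and it is inside by (R2). The assertion
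about the rectangle needs proof only when a counter increases, say the
first. We apply (R1) with $\nu=1$ at the cells
$(i+1,j),(i+1,j-1),\dots,(i+1,0)$ in turn. This shows that all of them
are inside and that $(i+1,-1)$ is not. The claim follows.

So some cell has the color {\sf reject}, contrary to (R2).
\end{proof}

Put $m_1=1+p^2$ and $m_2=1+p^2m_1$. For $n\geq2$ let $G_n$ be the group
of elements of $(\Z/p^n\Z)^*$ that are congruent to $1$ modulo $p^2$.
It is cyclic with generator $m_1$. Define
$\lambda_n\colon\Z^2\to G_n$ by $\lambda_n(i,j)=m_1^im_2^j$.

\begin{lem}\label{accept}
If $\MM$ accepts, then for some $n\ge2$ there is a coloring of $G_n$
whose pullback under $\lambda_n$ is admissible.
\end{lem}
\begin{proof}
Let $B$ be a bound for the counters during the computation. Give the
color {\sf box} to the cells of $[0,B]^2$. Give the color $s$ to the
cell $(i,j)$ whenever $\MM$ reaches the state $s$ with counters
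$(i,j)$. This coloring of $\Z^2$ satisfies (R1)--(R3), and its only
corner is the origin.

The integers $m_1$ and $m_2$ are multiplicatively independent, so
$\lambda_n$ is injective on $[-2,B+2]^2$ for large $n$. Transport the
colors of $[0,B]^2$ to $G_n$ by $\lambda_n$. The pullback consists of
translates of the colored square, and no $3\times3$ square meets two of
them. So (R1)--(R3) still hold, and the corners are the elements of
$\ker\lambda_n$. Finally, for $0\leq i<\#G_n$ give $m_1^i$ the color
$i\bmod\ell$. Then (R4) holds as well.
\end{proof}

\section{Undecidability for division towers}

We now attach a system of equations over $F$ to each machine $\MM$.

Let $\kappa$ be an algebraic extension of a finite field, and let
$a\in\kappa$ be an element that is not an $\ell$-th power. Then $a$
generates $\kappa^*/\kappa^{*\ell}$. A family of elements
$c_s\in\kappa$, one for each color $s$, determines a coloring of
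$\kappa\cup\{\infty\}$. An element $x\in\kappa$ has the color $s$ if
$x-c_s$ is not an $\ell$-th power, and $\infty$ has no colors. For
$(\xi,\eta)\neq(0,0)$ put $h=(\xi-c_s\eta)\eta^{\ell-1}$. Then
$\xi/\eta$ lacks the color $s$ if and only if $h=y^\ell$ for some $y$.
It has the color $s$ if and only if $h=a^ry^\ell$ for some $y\neq0$ and
some $r$ with $0<r<\ell$.

Consider elements $a,\theta,c,c_s$ of $\kappa$, with $a$ as above, and
nonzero pairs $(\xi_{ij},\eta_{ij})$ for $0\leq i,j\leq2$. By what we
have just said, the statement
\begin{equation}\label{star}
\theta=c,\quad\text{or the colored array }
(\xi_{ij}/\eta_{ij})_{i,j}\text{ is admissible}
\end{equation}
is expressed by an existential formula that does not depend on
$\kappa$. Over a field, disjunctions and inequations can be removed. So
we can compute from $\MM$ a finite set $\GG_\MM$ of polynomials over
$\Z$ such that \eqref{star} holds if and only if some tuple $y$ in
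$\kappa$ satisfies
\[
G\bigl(a,\theta,c,(c_s),(\xi_{ij}),(\eta_{ij}),y\bigr)=0
\quad\text{for all }G\in\GG_\MM.
\]

Now let $a$ and $\theta$ again be the algebraic integers fixed earlier.
Let $\Sigma(\MM)$ be the following list of conditions on unknowns
in~$F$.
\begin{enumerate}
\item[(S1)] The elements $b,e,c$ and all $c_s$ lie in $\CC$. Moreover
$b\neq0$, and $e,c$ and all $c_s$ lie in $\OO(b)$.
\item[(S2)] $R\in E(F)$, and $m_1^im_2^jR\neq0$ for $0\leq i,j\leq2$.
For each such $(i,j)$, the elements $\xi_{ij},\eta_{ij}$ lie in
$\OO(b)$, generate its unit ideal, and satisfy
$\xi_{ij}=x(m_1^im_2^jR)\,\eta_{ij}$.
\item[(S3)] $b'\in\BB$, and $\OO(b')$ contains the elements
\[
b',\qquad b/b',\qquad b'/b,\qquad e/b',\qquad \eta_{00}/b',\qquad
(\theta-c)/b'.
\]
\item[(S4)] The entries of $y$ lie in $\OO(b)$, and for all
$G\in\GG_\MM$,
\[
G\bigl(a,\theta,c,(c_s),(\xi_{ij}),(\eta_{ij}),y\bigr)\in e\,\OO(b).
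\]
\end{enumerate}
By \eqref{integral} and Proposition~\ref{gamma}, $\Sigma(\MM)$ can be
written as a finite system of polynomial equations. The system is
computable from $\MM$, and its coefficients lie in the fixed number
field $k(\theta)$.

\begin{prop}\label{sound}
If $\MM$ rejects, then $\Sigma(\MM)$ has no solution in $F$.
\end{prop}
\begin{proof}
Suppose that we have a solution. By Lemma~\ref{oneprime}(1) there is a
prime $w\in\Delta(b')$ that is not above $S$. By Theorem~\ref{cft}(3),
$a$ is not an $\ell$-th power in $\kappa(w)$, and $\ord_wb'\neq0$.
Condition (S3) now gives $\ord_wb=\ord_wb'>0$, so that $w\in\Delta(b)$.
It also shows that $e$, $\eta_{00}$ and $\theta-c$ vanish modulo $w$.
We denote reduction modulo $w$ by a bar. Since $\bar\eta_{00}=0$, we
have $\bar\xi_{00}\neq0$ by (S2). Hence
\[
\bar R=0\qquad\text{and}\qquad\bar\theta=\bar c.
\]

Color $\kappa(w)\cup\{\infty\}$ by means of the elements $\bar c_s$,
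and give each point of $E(\kappa(w))$ the colors of its $x$-coordinate.
Let $U=\gamma R-R$. By Proposition~\ref{gamma}, $U$ has $p$-power order
and $\gamma U=uU$.

\noindent{\bf Claim:} For every integer $m$ prime to $p$, the array
$(m_1^im_2^j\,m\bar U)_{0\leq i,j\leq2}$ is admissible.

\noindent{\bf Proof of Claim:} Let $\nu$ be a positive integer prime to
$p$. The automorphism $\gamma^\nu$ fixes $a,b,e,c$ and the $c_s$, and
hence it preserves $\OO(b)$. Apply it to (S2) and (S4), and reduce
modulo $w$. We find that \eqref{star} holds in $\kappa(w)$ for the
reductions of $\gamma^\nu\theta$, $\gamma^\nu\xi_{ij}$ and
$\gamma^\nu\eta_{ij}$, with the same $\bar c$ and $\bar c_s$. By
\eqref{theta} and the choice of $S$, the reduction of
$\gamma^\nu\theta$ is different from $\bar\theta=\bar c$. So the
reductions of the points $m_1^im_2^j\gamma^\nu R$ form an admissible
array.

Put $[\nu]=1+u+\dots+u^{\nu-1}$. Then $\gamma^\nu R=R+[\nu]U$, which
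reduces to $[\nu]\bar U$. Since $u\equiv1\pmod{p^2}$, we have
$[\nu]\equiv\nu\pmod p$ and $\ord_p([\nu]-[\nu'])=\ord_p(\nu-\nu')$. So
the integers $[\nu]$ with $p\nmid\nu$ represent all units modulo any
power of $p$. The claim follows.

Multiplication by $m_1$ and by $m_2$ is invertible on the group
generated by $\bar U$. Give the cell $(i,j)\in\Z^2$ the colors of
$m_1^im_2^j\bar U$. By the claim this coloring is admissible. Since
$m_1\equiv1\pmod p$, it is invariant under $p^r\eps_1$ for large $r$.
This contradicts Lemma~\ref{reject}.
\end{proof}

\begin{prop}\label{complete}
If $\MM$ accepts, then $\Sigma(\MM)$ has a solution in $F$.
\end{prop}
\begin{proof}
Take $n$ and a coloring of $G_n$ as in Lemma~\ref{accept}. Choose
$T\in E[\pp^\infty]$ with $p^nT=T_0$. The module $V=\OO_KT$ is equal to
$E[\pi^h]$ for some $h$. Let $M=k(V)$, a number field in $F$ that
contains $\theta$, and let
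\[
V'=\{U\in V:p^nU\neq0\}.
\]
The group $\{\pm1\}\times(1+p^2\Z_p)$ acts on $V'$, and its stabilizers
lie in $1+p^n\Z_p$. Choose a point $U_0$ in each orbit. For
$g\in1+p^2\Z_p$, give $\pm gU_0$ the colors of the class of $g$ in
$G_n$. In this coloring of $V'$, opposite points have the same colors,
and the array $(m_1^im_2^jU)_{0\leq i,j\leq2}$ is admissible for every
$U\in V'$.

\noindent{\bf Claim:} There are infinitely many primes $\qq\notin S$ of
$k$ that split completely in $M$, satisfy $\chi(\qq)=-[M:k]\,\iota$,
and have the property that the reduction of $\OO_KP$ modulo $\qq$
contains the reduction of $V$.

\noindent{\bf Proof of Claim:} Take $t$ as in Lemma~\ref{indivisible},
and choose an algebraic point $P'$ with $\pi^tP'=P$. Let
$M'=k(E[\pi^{h+t}])$ and $M''=M'(P')$. Since $M'\subset F$, we have
$M''\neq M'$. The extension $M''/k$ is Galois, and its degree is a
power of $p$ because $E[\pi]\subset E(k)$. So it is linearly disjoint
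from $k(a^{1/\ell})$, which has degree $\ell$ over $k$. By Chebotarev's
theorem, infinitely many primes $\qq\notin S$ have the required value
of $\chi(\qq)$ and split completely in $M'$ but not in $M''$.

For such a prime, the reduction $\bar P$ does not lie in
$\pi^tE(\kappa(\qq))$. The $\pp$-primary part of $E(\kappa(\qq))$ is a
cyclic $\OO_K$-module, equal to the $\pi^r$-torsion of the reduced
curve for some $r\geq h+t$. The component of $\bar P$ in this module
lies in $\OO_K\bar P$ and is not divisible by $\pi^t$. So it generates
a submodule that contains the $\pi^h$-torsion. The claim follows.

Fix such a prime $\qq$ of large norm, and a prime $\QQ$ of $M$ above
it. We identify the residue fields of all primes of $M$ above $\qq$
with $\kappa(\qq)$. Since $\chi(\qq)\neq0$, the element $a$ is not an
$\ell$-th power in this field. Choose $Q\in\OO_KP\subset E(k)$ with
$Q\equiv T\pmod\QQ$, and put
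\[
R=T-Q\in E(M).
\]
Reduction modulo $\QQ$ is injective on $V$. In particular $Q\neq0$, so
$Q$ and $R$ have infinite order. By Lemma~\ref{weil} there are elements
$\bar c_s\in\kappa(\qq)$ that give the reduction of $x(U)$ modulo $\QQ$
exactly the colors of $U$, for every $U\in V'$.

We use Proposition~\ref{gamma}(4) to choose elements of $\CC\cap k$ as
follows. First choose $b\in\BB$ with $\ord_\qq b=1$. Let $D$ be the
finite set of primes of $k$ at which $(a,b)$ is ramified. It contains
$v_0$ and $\qq$. Next choose $e$ with $\ord_\qq e=1$ that is a unit at
the other primes in $D$. Finally choose $c$ and the $c_s$ integral at
all primes in $D$, with $c\equiv\theta\pmod\QQ$ and with $c_s$ reducing
to $\bar c_s$ modulo $\qq$. Then (S1) holds.

The ring $\OO(b)\cap M$ consists of the elements of $M$ that are
integral at the primes above $D$. It is a principal ideal domain, so it
contains elements $\xi_{ij},\eta_{ij}$ that satisfy (S2).

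Take $b'$ as in Lemma~\ref{oneprime}(2). Condition (S3) has to be
checked above $v_0$ and at $\QQ$. Above $v_0$ the elements $b$ and $b'$
are units, and $e$, $\eta_{00}$ and $\theta-c$ are integral. At $\QQ$
the elements $b$, $b'$ and $e$ have order $1$. The elements $\eta_{00}$
and $\theta-c$ vanish modulo $\QQ$, the former because $R$ reduces to
zero. So (S3) holds.

For (S4), we first show that \eqref{star} holds modulo every prime
$\sigma^{-1}\QQ$ with $\sigma\in\Gal(M/k)$. The reduction of an element
modulo $\sigma^{-1}\QQ$ is the reduction modulo $\QQ$ of its image
under $\sigma$. If $\sigma\theta=\theta$, then the first alternative in
\eqref{star} holds. If $\sigma\theta\neq\theta$, then
\[
p^n(\sigma T-T)=\sigma T_0-T_0\neq0,
\]
so $\sigma T-T$ lies in $V'$. Since
$\sigma R=\sigma T-Q\equiv\sigma T-T\pmod\QQ$, the second alternative
holds.

By the Chinese remainder theorem there is therefore a tuple $y$ in
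$\OO(b)\cap M$ for which the values of all $G\in\GG_\MM$ vanish modulo
every prime of $M$ above $\qq$. These values lie in $\OO(b)$. The
element $e$ is a uniformizer at the primes of $M$ above $\qq$, and it
is a unit at the other primes above $D$. So (S4) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that Hilbert's Tenth Problem over $F$ is decidable. By
Lemma~\ref{coeff}, the set of machines $\MM$ for which $\Sigma(\MM)$
has a solution is then recursive. By Propositions~\ref{sound}
and~\ref{complete}, this set contains every accepting machine and no
rejecting machine. This contradicts Theorem~\ref{minsky}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
An elliptic curve over $\Q$ with complex multiplication is isogenous
over $\Q$ to one whose endomorphism ring is the maximal order of a
field $K$ of class number one. An isogeny over $\Q$ does not change
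$\Q(E[p^\infty])$. This field contains $K$, because an automorphism
that fixes $E[p^\infty]$ fixes every endomorphism of $E$. By
Theorem~\ref{cm} it is a tower that contains $K(\pp^\infty)$ for
$\pp\mid p$. This proves (1).

The group $\Gal(K(\pp^\infty)/K)$ is a quotient of the unit group of
$K_\pp$, so it is the product of a finite group and a power of $\Z_p$.
Hence $K(\pp^\infty)$ is finite over its intersection with the
$\Z_p^2$-extension of $K$. When $p$ splits, this intersection is the
field in (3). This proves (2) and (3). The field in (4) contains
$K(\pp^\infty)$ for every $\pp$ in the given set.
\end{proof}

\end{document}
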